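\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\kg}{\mathfrak g}
\newcommand{\kz}{\mathfrak z}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lie}{Lie}
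\DeclareMathOperator{\DR}{DR}

\begin{document}

\title[Hitchin eigenfunctions and real opers]{Harish-Chandra regularity for the quantum Hitchin system and the analytic Langlands correspondence for all simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantum Hitchin system is a global counterpart of the Hotta--Kashiwara system. We prove the analogue of Harish-Chandra's regularity theorem for it, for every complex simple group $G$ and every unmarked complex curve of genus at least two. Its solutions are locally integrable on the stack of $G$-bundles and square integrable on the moduli space. On each component they form an orthogonal basis of $L^2$, indexed by the opers with real monodromy. This is the analytic Langlands correspondence conjectured by Etingof, Frenkel and Kazhdan.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

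Let $X$ be a complex projective curve of genus $g\ge2$, let $G$ be a complex simple group and let $\Bun$ be the stack of $G$-bundles on $X$. Beilinson and Drinfeld \cite{BD} showed that the global differential operators on half-forms on $\Bun$ commute, and that their characters are the \textsl{opers} for the dual group. Each oper thus defines a holonomic $\cD$-module, the \textsl{quantum Hitchin system}. When $X$ is replaced by a cuspidal cubic, the semistable bundles form the stack $\kg/G$. The corresponding system is the module of Hotta and Kashiwara \cite{HK}, whose solutions are the invariant eigendistributions.

Harish-Chandra \cite{HC} proved that invariant eigendistributions are locally integrable. Galina and Laurent \cite{GL} traced this to a property of the Hotta--Kashiwara module which they call \textsl{tameness}: along each stratum, the roots of a quasi-homogeneous $b$-function exceed minus the trace of a contracting vector field. More generally, they sought to read the $L^p$ behaviour of solutions from the algebra of a holonomic module. For the Hitchin system, this question lies at the centre of the Langlands program for complex curves. After a proposal of Teschner \cite{Te} for $SL_2$, Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2} made three conjectures.

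(i) The Hecke operators on $L^2(\Bun)$ are compact and have no common kernel.

(ii) The Hitchin system and its complex conjugate have a common single-valued solution exactly when the oper has real monodromy, and this solution is square integrable.

(iii) These solutions are the Hecke eigenfunctions, and they span $L^2(\Bun)$.

The established cases concern $PGL_2$ on curves of genus zero or one with marked points \cite{EFK1,EFK3,Kl}. In higher genus, Braverman and Kazhdan \cite{BK2} conjectured that orbital integrals of test densities on $\Bun$ converge and are square integrable. For results in rank two, see \cite{BKP,KP}. The discreteness of real opers was proved by Faltings \cite{Fa} for $SL_2$ and by Dimakis and Wentworth \cite{DW} for $SL_n$.

We prove (i), (ii) and (iii) for all simple groups and all unmarked curves of genus at least two. There are two steps.

The first step is analytic. Near a very unstable bundle, every distribution on $\Bun$ is tame, with a margin proportional to $g-1$. The contraction involved comes from Drinfeld and Gaitsgory \cite{DG}, whose work also underlies the boundedness statement in \cite[\S3]{BK2}. It allows us to move all test densities into one relatively compact chart, on which a large Hecke operator becomes compact. We deduce that a Hecke eigendistribution with \emph{nonzero} eigenvalue is square integrable.

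The second step shows that the eigenvalues cannot all vanish, and recovers the oper from them. For $PGL_n$ there is a scalar differential equation for the first Hecke operator \cite{EFK2}, because the standard representation stays irreducible under the principal $\mathfrak{sl}_2$. In types $D$, $E$ and $F$ there is no such representation, and the Hecke correspondences are in general singular. We construct instead a homomorphism from the ring of Pl\"ucker coordinates of the universal oper to the operators on distributions. The Nullstellensatz on a flag variety then shows that the derivatives of any Hecke operator generate the unit ideal. This construction combines the local theorem of \cite{BD} with Kashiwara's sesquilinear pairings \cite{Ka}, which were brought to the subject in \cite{EFK1}.

We use the regularity and irreducibility of the Hitchin system \cite{AGKRRV,FR} and the geometric Langlands theorem \cite{GR} only through Lemma \ref{lem:sol} and \cite[Theorem 1.10]{EFK2}. We do not treat marked points or local fields other than $\C$.

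Section \ref{sec:main} contains the definitions and the statements. Section \ref{sec:tame} carries out the first step. Section \ref{sec:opers} carries out the second and ends with the proofs of the main theorems.

\section{The main results}\label{sec:main}

\subsection{Half-densities on the stack of bundles}

Throughout, $X$ is smooth, connected and projective of genus $g\ge2$. The group $G$ is connected and simple, of any isogeny type, and $G^\vee$ is its dual. The components of $\Bun$ are indexed by $\pi_1(G)$. We denote by $K$ the canonical bundle of $\Bun$.

If $L$ is a holomorphic line bundle, $|L|$ is the real line bundle whose transition functions are the absolute values of those of $L$. Thus $|K_Y|^2$ is the density bundle of a complex manifold $Y$, and the sections of $|K|$ are half-densities.

Let $\Bun^\circ$ be the manifold of stable bundles whose automorphism group is the centre of $G$. Let $\Bun^{vs}\subset\Bun^\circ$ be the dense open set of those having no nonzero nilpotent Higgs field. We write $\cH$ for the Hilbert space of square integrable half-densities on $\Bun^\circ$.

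A \textsl{chart} is a complex manifold with a smooth map to $\Bun$, that is, a family of bundles with surjective Kodaira--Spencer map.

\begin{dfn}
A \textsl{distribution} on $\Bun$ is a collection of generalized sections of $|K|$, one on each chart, compatible with pull-back by submersions over $\Bun$. Their space is denoted by $\cD'$. A \textsl{test density} on a chart $Y$ is a smooth compactly supported section of $|K_Y|^2\otimes|K|^{-1}$.
\end{dfn}

A distribution $T$ and a test density $\varphi$ have a pairing $\scal T\varphi$. The \textsl{orbital integral} $\varphi^\flat$ is the half-density on $\Bun^\circ$ obtained by integrating $\varphi$ along the fibres, so that $\int_Yf\varphi=\int_{\Bun^\circ}f\varphi^\flat$. The fibres are not closed in $Y$. A priori $\varphi^\flat$ is therefore defined only for $\varphi\ge0$, and it may be infinite.

\subsection{The quantum Hitchin system}

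Fix a square root of $K_X$. It determines a square root $K^{1/2}$ and a component $\Op$ of the space of $G^\vee$-opers on $X$. By \cite{BD}, the algebra $A=\C[\Op]$ is the algebra of global differential operators on $K^{1/2}$ over each component of $\Bun$. So $A\otimes\bar A$ acts on $\cD'$. For $\chi,\chi'\in\Op$ we consider the system
\begin{equation}\label{eq:hitchin}
a\psi=\chi(a)\psi,\qquad \bar a\psi=\overline{\chi'(a)}\,\psi\qquad(a\in A).
\end{equation}
It is elliptic on $\Bun^{vs}$. We denote by $\chi^*$ the image of $\chi$ under the diagram automorphism $-w_0$. An oper is \textsl{real} if its monodromy representation is isomorphic to its complex conjugate.

\subsection{Hecke operators}

Let $\lambda$ be a dominant coweight of $G$, let $\lambda^*=-w_0\lambda$, and let $x\in X$ be a point with a local coordinate. Consider the stack of pairs of bundles identified outside $x$, in relative position at most $\lambda$. Let $Z_\lambda$ be its functorial resolution of singularities. The two projections $q_1,q_2:Z_\lambda\to\Bun$ are smooth and projective.

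There is a canonical holomorphic section $\omega_\lambda$ of $K_{q_2}\otimes q_2^*K^{1/2}\otimes q_1^*K^{-1/2}$, which has no zero where the relative position is exactly $\lambda$. It is constructed on that locus in \cite{BD}, and it extends because Schubert varieties have rational singularities; see \cite{BK1} and \cite[\S1.2]{EFK2}. The Hecke operator is
\[
H_\lambda(x)\,T=q_{2*}\bigl(|\omega_\lambda|^2\,q_1^*T\bigr).
\]
It acts on $\cD'$, depending smoothly on $x$. It also acts on measurable half-densities on $\Bun^\circ$ with values in $[0,\infty]$. We use three identities between the kernels, found in the same references:
\begin{itemize}
\item operators at distinct points commute;
\item $H_\lambda(x)H_\mu(x)=H_{\lambda+\mu}(x)$;
\item the transpose of $H_\lambda(x)$ is $H_{\lambda^*}(x)$.
\end{itemize}

Let $\varphi$ be a test density on $Y$. The manifold $Y\times_{\Bun,q_2}Z_\lambda$ is proper over $Y$ and is a chart by means of $q_1$. On it, $H_\lambda^t\varphi=|\omega_\lambda|^2\varphi$ is a test density, and
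\begin{equation}\label{eq:transpose}
\scal{H_\lambda T}{\varphi}=\scal T{H_\lambda^t\varphi},\qquad (H_\lambda^t\varphi)^\flat=H_{\lambda^*}\varphi^\flat .
\end{equation}

\subsection{Regularity and the spectral theorem}

\begin{thm}\label{thm:reg}
Let $T\in\cD'$ be annihilated by an ideal of finite codimension in $A\otimes\bar A$. Then $T$ is a locally integrable function on every chart and is square integrable on $\Bun^\circ$. It is the orbital integral of a test density, and a finite sum of solutions of systems \eqref{eq:hitchin}.

Every smooth solution of \eqref{eq:hitchin} on $\Bun^{vs}$ extends uniquely to a solution in $\cD'$. In particular it belongs to $\cH$.
\end{thm}

\begin{thm}\label{thm:hecke}
Let $\lambda$ range over the nonzero dominant coweights.
\begin{enumerate}
\item The $H_\lambda(x)$ are commuting compact normal operators on $\cH$.
\item If, for one $\lambda$, a distribution $T\in\cD'$ is killed by $H_\lambda(x)$ for all $x$ in a nonempty open subset of $X$, then $T=0$.
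\end{enumerate}
\end{thm}

\begin{thm}\label{thm:alc}
\
\begin{enumerate}
\item The system \eqref{eq:hitchin} has a nonzero solution if and only if $\chi$ is real and $\chi'=\chi^*$. The space $\cE_\chi$ of solutions then has dimension one on each component of $\Bun$.
\item The real opers form a discrete set, and there is an orthogonal decomposition
\[
\cH=\widehat{\bigoplus_{\chi\ \mathrm{real}}}\ \cE_\chi .
\]
\item The joint eigenspaces of the Hecke operators are lines, and each $\cE_\chi$ is the sum of $|\pi_1(G)|$ of them. If $\beta_\lambda(x)$ are the eigenvalues on one of these lines, then $\chi$ is the Miura transform of the function $u$ defined by $\scal\lambda u=\partial_x\log\beta_\lambda(x)$.
\end{enumerate}
\end{thm}

The Miura transform is recalled in \S\ref{sec:inv}. Other conventions for the dual group may replace $\chi$ by $\chi^*$ in the last formula. These theorems contain Conjectures 1.2, 1.7 and 1.11 of \cite{EFK2} for unmarked complex curves. We follow the numbering of the arXiv version of that paper.

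\section{Tame half-densities}\label{sec:tame}

\subsection{Correspondences}

\begin{lem}\label{lem:radon}
Let $p:W\to Y$ and $p':W\to Y'$ be submersions. Let $L\varphi=p'_*(a\,p^*\varphi)$, where $a$ is a smooth compactly supported kernel on $W$. Then $L$ is bounded for every $C^N$ norm, and its transpose preserves integrable functions.

Assume that the restriction of $p$ to each fibre of $p'$ is a submersion almost everywhere. Then $L$ is compact for every $C^N$ norm, and its transpose takes finite measures to integrable functions.
\end{lem}

\begin{proof}
Lift a vector field $\xi$ from $Y'$ to $W$. This gives $\xi L\varphi=L_0\varphi+\sum L_j(\xi_j\varphi)$, where the $\xi_j$ are vector fields on $Y$ and the $L_j$ have the same form as $L$, with the same $W$. So it suffices to treat $N=0$, where the first assertions are clear.

Let $\Sigma$ be the closed set where $(p,p')$ is not a submersion. Choose smooth functions $\zeta_n$, equal to $1$ near $\Sigma$, which decrease to its characteristic function. The operator defined by $(1-\zeta_n)a$ has a smooth Schwartz kernel. The one defined by $\zeta_na$ has norm at most $\sup p'_*(\zeta_n|a|)$. This tends to $0$ by Dini's theorem, since $\Sigma$ is negligible in each fibre. So $L$ is a norm limit of operators with smooth kernels, which proves the last two assertions.
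\end{proof}

Let $Y$ and $Y'$ be charts. We call $L$ a \textsl{transfer} when $W=Y\times_\Bun Y'$ and $a$ is a density along the fibres of $p$. A transfer acts on test densities, and
\[
\scal T{L\varphi}=\scal T{(p_*a)\varphi}\qquad(T\in\cD').
\]
A composite of transfers is a transfer. Suppose that every bundle parametrized by a compact set $C\subset Y$ occurs in an open set $U\subset Y'$. We can then choose $a\ge0$ supported over $U$, with $p_*a=1$ on $C$. This moves test densities from $C$ to $U$ without changing their pairings or their orbital integrals.

Fix a point $x_0\in X$. Let $r:\Bun_I\to\Bun$ be the stack of bundles with a Borel reduction at $x_0$. Modifications at $x\neq x_0$ carry this reduction along.

\begin{lem}\label{lem:dom}
Let $\lambda$ and $\mu$ be dominant, with $\mu$ a nonzero element of the coroot lattice. Let $C$ be a compact subset of a chart. For $k$ large and every $E$ in $C$, the map to $\Bun$ from the variety of modifications of $E$ of type $\lambda+k\mu$ at $x$ is smooth on a dense open set. The same holds for $\Bun_I$ if $x\ne x_0$.
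\end{lem}

\begin{proof}
All bundles are trivial on $X\setminus x$ \cite{DSi}, and the trivializations can be chosen to match given reductions at $x_0$. Since $G$ is simple, the Schubert varieties of types $\lambda+k\mu$ increase with $k$ and exhaust a component of the affine Grassmannian. So their images cover a component of $\Bun$ or $\Bun_I$. A complex variety is not a countable union of proper subvarieties. Hence for large $k$ the map is dominant, and therefore generically smooth. For fixed $k$ this condition is open in $E$, and we conclude by compactness.
\end{proof}

\subsection{Very unstable bundles}

Each bundle has a Harder--Narasimhan type $\nu$, which is a dominant rational coweight \cite{AB}. We call the bundle \textsl{deep} if $\scal\alpha\nu>2g-2$ for some simple root $\alpha$.

\begin{lem}\label{lem:model}
Let $E$ be deep of type $\nu$. There is a chart $V=V_0\times V_+$, a product of balls centred at $E$, and a linear action of $\C^*$, trivial on the first factor and with positive weights on the second, such that:
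\begin{enumerate}
\item for $0<|t|\le1$, the map $t:V\to V$ is a map over $\Bun$;
\item the bundles outside $V_0\times\{0\}$ have type strictly smaller than $\nu$;
\item the family is trivialized at $x_0$, and $t$ acts on the flag variety there through a cocharacter $\gamma$ of $G$;
\item $K|_V$ has a generating section of some weight $\kappa>0$. If $m$ is the sum of the weights on $V_+$ and $d>0$ is the sum of the positive weights of $\gamma$ on $\kg$, then
\[
2m-\kappa=2(g-1)d .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $P=MU$ be the maximal parabolic subgroup attached to $\alpha$. It contains the canonical parabolic subgroup of $E$. The bundles associated with the graded pieces of $\Lie U$ have all their slopes greater than $2g-2$, so they have no $H^1$. Hence $E$ reduces to $M$.

A central cocharacter $\gamma$ of $M$ now acts on $E$, and $\ad E=\bigoplus\kg_j$ is the sum of its weight bundles. Choose $\gamma$ so that $\Lie U$ has negative weights. Then
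\[
H^0(\kg_j)=H^1(\kg_{-j})=0\qquad(j>0).
\]

The bundles near $E$, trivialized to a high order at $x_0$, form a chart. On it, $\gamma$ acts by changing the trivialization and fixes a point over $E$. Linearize the action of the unit circle at this point, and take an invariant complement to the kernel of the Kodaira--Spencer map. This complement is isomorphic to $H^1(\ad E)$, whose weights are nonnegative. A small product of balls in it is stable under all $t$ with $|t|\le1$. This gives (1) and (3).

Near $0$ all types are at most $\nu$. The locus of type $\nu$ is an invariant submanifold whose tangent space at $0$ lies in $H^1(\kg_0)$. So it is fixed pointwise, which gives (2).

Averaging over the circle gives a generating section of $K$ that has a weight. By Riemann--Roch,
\[
\kappa=\sum_jj\bigl(h^1(\kg_j)-h^0(\kg_j)\bigr)=-2\sum_{j>0}j\deg\kg_j,\qquad
m=\sum_{j>0}j\bigl((g-1)\rk\kg_j-\deg\kg_j\bigr).
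\]
This proves (4).
\end{proof}

\begin{rmk}
Let $\eta$ be the vector field generating the action. In the trivialization (4), every $T\in\cD'$ satisfies $(\eta+\kappa/2)T=0$. This is a monodromic quasi-$b$-function in the sense of \cite{GL}. Its root exceeds $-\mathrm{Tr}(\eta)=-m$ by $(g-1)d$. So the equation is tame, precisely because $g\ge2$.
\end{rmk}

\begin{prop}\label{prop:retract}
There is a relatively compact semi-algebraic open subset $\Omega$ of an algebraic chart, in which every stable bundle occurs, with the following property. For each compact subset $C$ of a chart there are transfers $R_i$ to $\Omega$, with nonnegative kernels, such that $\sum\|R_i\|_{C^N}<\infty$ for all $N$ and such that $R=\sum R_i$ satisfies
\[
\scal T{R\varphi}=\scal T\varphi,\qquad (R\varphi)^\flat=\varphi^\flat .
\]
Here $T\in\cD'$, the test density $\varphi$ is supported in $C$, and $\varphi\ge0$ in the second formula.
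\end{prop}

\begin{proof}
Only finitely many types are not deep. Every bundle specializes to a bundle of the same type which carries a Yang--Mills connection, and such bundles of a given type form a compact family \cite{AB}. The image of an open subset of a chart is open. So all the bundles that are not deep occur in a finite union $\Omega$ of balls.

Call a compact set \textsl{good} if the conclusion holds for it. Call a bundle good if it occurs at an interior point of a good set. By transfers and a partition of unity, a compact set which parametrizes only good bundles is good. Bundles occurring in $\Omega$ are good. Each type has finitely many smaller ones. By induction it thus suffices to show that a deep bundle $E$ is good when all bundles of smaller type are.

Take the chart $V$ of Lemma \ref{lem:model}, and put $t=1/2$ and $e=2(g-1)d$. By (1) and (4), we have $\scal T\varphi=t^e\scal T{\varphi\circ t}$ when $\varphi$ is supported in $tV$. Let $\zeta$ be a radial decreasing cut-off function on $V_+$, equal to $1$ near $0$, and put $\sigma=\zeta-\zeta\circ t^{-1}\ge0$. If $\varphi$ is supported in a small compact neighbourhood of $0$, then
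\[
\varphi=\sum_{j<J}(\sigma\circ t^{-j})\,\varphi+(\zeta\circ t^{-J})\,\varphi .
\]
Therefore
\[
\scal T\varphi=\sum_{j<J}t^{je}\scal T{\sigma\cdot(\varphi\circ t^j)}+t^{Je}\scal T{\zeta\cdot(\varphi\circ t^J)} .
\]
The $C^N$ norms of the $\varphi\circ t^j$ are bounded by a constant times that of $\varphi$. So the last term tends to $0$.

The densities $\sigma\cdot(\varphi\circ t^j)$ are supported in a fixed compact set disjoint from $V_0\times\{0\}$. This set is good by (2). Let $R'_i$ be its transfers. The operators $\varphi\mapsto t^{je}R'_i(\sigma\cdot(\varphi\circ t^j))$ are then transfers with summable norms, and they satisfy the first formula. The second follows by monotone convergence, since $V_0\times\{0\}$ is negligible.
\end{proof}

Fix a test density $\varphi_0\ge0$ which is positive on $\overline\Omega$, and put $\psi_0=\varphi_0^\flat$. It is positive on $\Bun^\circ$. By the proposition, every test density $\varphi$ satisfies
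\begin{equation}\label{eq:dominate}
|\varphi|^\flat\le\mathrm{const}\cdot\psi_0 .
\end{equation}

We also need a twisted estimate. Let $K_r$ be the relative canonical bundle of $r:\Bun_I\to\Bun$. A section of $|K|^c|K_r|^\tau$ on $\Bun_I$ is said to be of \textsl{type} $(c,\tau)$. We integrate such sections on charts by means of fixed smooth metrics.

\begin{lem}\label{lem:twist}
Let $C$ be a compact subset of a chart of $\Bun$. Then
\[
\int_{r^{-1}C}w\le\mathrm{const}\int_{r^{-1}\Omega}w
\]
for every $w$ of type $(c,\tau)\in[\frac12,1]\times[\frac12,2]$ which is either a positive generalized section or a nonnegative measurable section. The constant does not depend on $w$, $c$ or $\tau$.
\end{lem}

\begin{proof}
We use the same induction. Give the flag variety a volume form invariant under a maximal compact subgroup which contains the circle of $\gamma$. For $|t|\le1$, the complex Jacobian $J_t$ of $\gamma(t)$ then satisfies $|J_t|\le|t|^{-d}$. Indeed $|J_t|$ is a ratio of norms in the representation of highest weight $2\rho$, where the extreme weights of $\gamma$ are $\pm d$.

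Under $t$, the mass of $w$ on a subset of $r^{-1}V$ is multiplied by at most
\[
|t|^{2m-c\kappa}\sup|J_t|^{2-\tau}\le|t|^{2(g-1)d-(2-\tau)d}\le|t|^{d/2}.
\]
So the same geometric series converges, uniformly in $c$ and $\tau$.
\end{proof}

\subsection{A positive distribution}

\begin{prop}\label{prop:finite}
The half-density $\psi_0$ is finite almost everywhere.
\end{prop}

\begin{proof}
We begin with a remark. Let $w\neq0$ be a positive distribution and let $E$ be in its support. By Lemma \ref{lem:dom} and the symmetry of the correspondence, we can choose $\lambda$ so that $(q_1,q_2)$ is a submersion, and $\omega_\lambda\neq0$, at a point over $(E,E')$, for all $E'$ in a dense Zariski open subset of any prescribed component. Near such an $E'$, the measure $H_\lambda w$ dominates a positive continuous half-density. Since $\scal{H_\lambda w}{\varphi_0}<\infty$, it follows that $\psi_0$ is finite almost everywhere.

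So it suffices to construct one such $w$. We may assume that $G$ is simply connected: a distribution for the simply connected cover descends after summation over its twists by $H^1(X,\pi_1(G))$. Let $S$ be the set of $(c,\tau)\in[\frac12,1]\times[\frac12,2]$ for which $\Bun_I$ has a nonzero positive generalized section of type $(c,\tau)$. We will show that $(1,2)\in S$. Integration along $r$ then gives $w$.

\smallskip
\textsl{(a) The set $S$ is closed.} By Lemma \ref{lem:twist}, we may normalize positive sections so that their integral against $\varphi_0$ is $1$, and their masses on compact sets are then uniformly bounded. A weak limit on a countable atlas is a positive section of the limiting type. Its integral against $\varphi_0$ is still $1$.

\smallskip
\textsl{(b) We have $(c,c)\in S$ for $c<1$.} The anticanonical bundle of $\Bun_I$ has level $2h^\vee$ and weight $2\rho$, where $h^\vee$ is the dual Coxeter number. Its sections form the corresponding space of conformal blocks \cite{LS}. By factorization \cite{TUY}, the dimension of this space is at least the fusion multiplicity of $2\rho$ in $\rho\otimes\rho$ at level $2h^\vee$, which is $1$. Let $\theta$ be a nonzero section. Then $w=|\theta|^{-c}$ has type $(c,c)$, and we claim that it is locally integrable.

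Each minimal parahoric subgroup at $x_0$ gives a $\mathbb P^1$-bundle $\Bun_I\to\Bun_i$ over a smooth stack. On its fibres, $\theta$ is a form of degree $2$. For such a form $f$ and $c<1$, homogeneity and compactness give
\[
\int_{\mathbb P^1}|f|^{-c}\le\mathrm{const}\cdot\|f\|^{-c}\le\mathrm{const}\cdot|f(b)|^{-c}\qquad(b\in\mathbb P^1).
\]
Let $Y$ be a chart of $\Bun_I$ on which $w$ is locally integrable. Then $Y\times_{\Bun_i}\Bun_I$ is a chart, and it is a $\mathbb P^1$-bundle over $Y$ with a tautological section. Taking $b$ on this section shows that $w$ is locally integrable on the new chart.

So the nonempty set of points near which $w$ is integrable is a union of fibres of each $\Bun_I\to\Bun_i$. The minimal parahoric subgroups generate the loop group. By uniformization, this set is therefore the whole of $\Bun_I$.

\smallskip
\textsl{(c) The set of $\tau\in[1,2]$ with $(1,\tau)\in S$ is open in $[1,2]$.} Hecke operators at $x\ne x_0$ act on sections of type $(1,\tau)$, and the initial remark applies to them. Suppose $(1,\tau_0)\in S$. Then some positive generalized section of this type dominates a positive continuous section on a small ball $D$ lying over $\Bun^\circ$.

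Choose rational sections $f$ of $K$ and $f'$ of $K_r$ which are regular and invertible on $\overline D$. Put $w_\tau=1_D\,|f|\,|f'|^\tau$. Then $w_{\tau_0}$ is locally integrable on $\Bun_I$.

Up to bounded factors, $\int_{r^{-1}\Omega}w_\tau$ is a finite sum of integrals of $F_0F_1^\tau$ over bounded semi-algebraic sets, with $F_0$ and $F_1$ semi-algebraic. After rectilinearization \cite{BM}, its convergence amounts to finitely many strict linear inequalities in $\tau$. So it converges for $\tau$ near $\tau_0$. By Lemma \ref{lem:twist}, $w_\tau$ is then locally integrable everywhere.

\smallskip
By (a) and (b) we have $(1,1)\in S$. By (a) and (c) we have $(1,2)\in S$.
\end{proof}

\subsection{Eigendistributions of one Hecke operator}

\begin{prop}\label{prop:bounded}
The Hecke operators are bounded on $\cH$, and $\psi_0\in\cH$. Consequently all orbital integrals belong to $\cH$, and $\cH\subset\cD'$.
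\end{prop}

\begin{proof}
By \eqref{eq:transpose} and \eqref{eq:dominate}, both $H_\lambda\psi_0$ and $H_{\lambda^*}\psi_0$ are at most a constant times $\psi_0$. The kernel is nonnegative and $0<\psi_0<\infty$ almost everywhere. So Schur's test shows that $H_\lambda$ is bounded.

Every bundle $E$ has a modification $E'$ in $\Bun^\circ$. Choose a test density $\varphi\ge0$ on a chart over $\Bun^\circ$, positive at $E'$. Then $\varphi^\flat$ is continuous with compact support. For a suitable $\lambda$, the test density $H^t_\lambda\varphi$ is positive at a point over $E$, and its orbital integral $H_{\lambda^*}\varphi^\flat$ is in $\cH$. We can transfer $\varphi_0$ to the sets where finitely many of these densities are positive. This bounds $\psi_0$ by an element of $\cH$.

The remaining assertions follow from \eqref{eq:dominate} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}\label{prop:riesz}
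Let $\mu=\mu^*$ be a nonzero dominant element of the coroot lattice. Then $H_\mu(x)$ is compact on $\cH$. If $T\in\cD'$ is killed by a power of $H_\mu(x)-\beta$ with $\beta\ne0$, then $T\in\cH$, and $T$ is the orbital integral of a test density.
\end{prop}

\begin{proof}
The operator $H_\mu(x)$ is self-adjoint, so we may replace it by a power $H=H_{k\mu}(x)$. Choose $k$ as in Lemma \ref{lem:dom} for $C=\overline\Omega$.

Let $\cB_N$ be the closure of the space of test densities on $\Omega$ in the $C^N$ norm. Apply Proposition \ref{prop:retract} to the compact set supporting all the $H^t\varphi$, and put $Q=RH^t$. This operator acts on each $\cB_N$, and
\begin{equation}\label{eq:Q}
\scal T{Q\varphi}=\scal{HT}\varphi,\qquad (Q\varphi)^\flat=H\varphi^\flat .
\end{equation}

Each $R_iH^t$ is defined by a smooth kernel on the fibre product of two charts with $Z_{k\mu}$. Its fibre over a point $E$ of the target $\Omega$ is a base change of the variety of modifications of $E$. By the choice of $k$, both parts of Lemma \ref{lem:radon} apply. The series $\sum R_iH^t$ converges in norm. So $Q$ is compact on every $\cB_N$, and its transpose takes finite measures to integrable functions.

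Let $P$ be the Riesz projector of $Q$ at $\beta$ on $\cB_0$, and let $\cG$ be its finite dimensional range. The resolvents on $\cB_0$ and $\cB_N$ agree on $\cB_N$, so $P$ restricts to the Riesz projector on $\cB_N$. Since $\cB_N$ is dense in $\cB_0$, we get $\cG=P\cB_N$. Thus $\cG$ consists of smooth test densities supported in $\overline\Omega$.

Let $\cE$ be the space of distributions killed by a power of $H-\beta$, and let $T\in\cE$. It is continuous on some $\cB_N$. By \eqref{eq:Q} it vanishes on the kernel of $P$ in $\cB_N$. So $T=T\circ P$, and $T$ is a finite measure on $\Omega$. Since $H\cE=\cE$, formula \eqref{eq:Q} now shows that $T$ is integrable on $\Omega$. By Proposition \ref{prop:retract}, $T$ is locally integrable on every chart and is determined by its restriction to $\Omega$.

It follows that $\scal T\varphi=\int T\varphi^\flat$ for $\varphi\in\cB_0$, and that $\cE$ embeds in the dual of $\cG^\flat$. On the other hand $\cG^\flat\subset\cH\cap\cE$, by Proposition \ref{prop:bounded} and \eqref{eq:Q}. Comparing dimensions gives $\cE=\cG^\flat$.

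Finally let $\varepsilon>0$. Write $\cB_0=\cG_\varepsilon\oplus\cB'$, with $\cG_\varepsilon$ of finite dimension and $Q$ of spectral radius less than $\varepsilon$ on $\cB'$. For $\varphi\in\cB'$ we have $\|H^n\varphi^\flat\|=O(\varepsilon^n)$. So $\varphi^\flat$ is killed by the spectral projector of $H$ for $\{|\beta|>\varepsilon\}$. The space $\cB_0^\flat$ contains all continuous compactly supported half-densities on $\Bun^\circ$, hence is dense in $\cH$. This spectral projector therefore has finite rank, and $H$ is compact.
\end{proof}

\section{Hecke operators and opers}\label{sec:opers}

\subsection{Pairings and the universal oper}

We recall two results. A \textsl{pairing} between $\cD$-modules $M$ and $M'$ on a complex manifold is a $\cD\otimes\bar\cD$-linear map from $M\otimes\overline{M'}$ to distributions, or to currents of top degree in the case of right modules. We write $\DD$ for Verdier duality.

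\begin{thm}[{\cite{Ka}; see also \cite[Ch.~12]{Mo}}]\label{thm:kashiwara}
For regular holonomic modules, pairings correspond bijectively to morphisms $\DR(M)\to\DD\,\overline{\DR(M')}$. Call a pairing nondegenerate if this morphism is invertible. The direct image of a nondegenerate pairing under a projective map, defined by integration of currents, is nondegenerate.
\end{thm}

Let $\Gr$ be the affine Grassmannian at $x$, and let $O$ be the completed local ring of $X$ at $x$. Let $\cL$ be the critical line bundle on $\Gr$, that is, the restriction of $q_1^*K^{1/2}\otimes q_2^*K^{-1/2}$ to a fibre of $q_2$. For a representation $V$ of $G^\vee$, let $\cI_V$ be the right $\cD$-module on $\Gr$ given by the Satake equivalence, and put
\[
\cV_V=\Gamma(\Gr,\cI_V\otimes\cL^{-1})^{G(O)} .
\]
We write $\cI_\lambda$ and $\cV_\lambda$ for the irreducible representation $V_\lambda$. We choose highest weight vectors $v_\lambda$ so that $v_\lambda v_\mu=v_{\lambda+\mu}$ for the Cartan product $V_\lambda\otimes V_\mu\to V_{\lambda+\mu}$.

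Let $x$ vary in a coordinate disc. Translation of the coordinate identifies the spaces $\cV_V$ at different points. The family of Grassmannians also has a canonical connection, which moves $x$ infinitesimally and keeps the two bundles and their identification fixed. The horizontal lift of $\partial_x$ acts on $\cI_V$, and induces an operator $\nabla$ on $\cV_V$.

Let $p_{-1}$ be the sum of the negative Chevalley generators of $\kg^\vee$. Let $(p_i)$ be the usual homogeneous basis of the centralizer of the opposite principal nilpotent element.

\begin{thm}[{\cite[\S\S5.4, 5.5, 8.1]{BD}; see also \cite{Ra}}]\label{thm:BD}
\
\begin{enumerate}
\item The space $\kz=\cV_\C$ is a differential polynomial algebra $\C[\partial^jt_i]$. It acts on half-forms through the surjection $\kz\to A$ given by restricting opers to the formal disc at $x$.
\item Convolution of sections makes $V\mapsto\cV_V$ a tensor functor to $\kz$-modules. It can be identified with $V\mapsto\kz\otimes V$ in such a way that
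\[
\nabla=\partial+p_{-1}+\sum t_ip_i .
\]
\item The lowest eigenvalue of loop rotation on $\cV_\lambda$ is $-\scal\rho\lambda$, and it is simple. Its eigenvector $s_\lambda=1\otimes v_\lambda$ restricts on the open orbit to a nonzero multiple of $\omega_\lambda$.
\end{enumerate}
\end{thm}

\subsection{Matrix Hecke operators}

The module $\cI_\lambda$ is the intersection cohomology module of a Schubert variety. By Theorem \ref{thm:kashiwara}, it has a nondegenerate pairing $S_\lambda$ with itself, unique up to a scalar. On the open orbit, $S_\lambda$ is the pairing $\omega\wedge\overline{\omega'}$ of top forms. There is no nonzero pairing between $\cI_\lambda$ and $\cI_\mu$ for $\lambda\ne\mu$.

For $v,v'\in\cV_\lambda$, the current $S_\lambda(v,v')$ has compact support, takes values in $|\cL|^{-2}$ and is invariant under $G(O)$. We define an operator $h_\lambda(v,v')$ on $\cD'$ by integrating $q_1^*T$ against this current along the fibres of $q_2$. It is linear in $v$ and antilinear in $v'$.

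Let us make this definition precise. The sections $v$ and $v'$ are supported scheme-theoretically on a closed subscheme $Z\subset\Gr$ of finite type. Embed $Z$ in a manifold. Then $S_\lambda(v,v')$ is a current on this manifold which is killed by the ideal of $Z$ and by its conjugate.

Over a chart $Y$ of bundles trivialized to a high order at $x$, the correspondence is $Y\times Z$, and $q_1$ is smooth on each $Y\times\{u\}$. Extend $q_1$ locally and holomorphically to the ambient manifold. Then $q_1^*T$ is a smooth function of $u$ with values in the distributions on $Y$, so it can be paired with the current. Two extensions change this function by an element of the ideal of $Z$ plus its conjugate, and give the same result. By $G(O)$-invariance, the result descends to $\Bun$.

\begin{lem}\label{lem:matrix}
For a suitable normalization of the $S_\lambda$, the following hold.
\begin{enumerate}
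\item $h_0(a,1)=a$ for $a\in\kz$, and $h_\lambda(s_\lambda,s_\lambda)=H_\lambda(x)$.
\item $\partial_x\,h_\lambda(v,v')=h_\lambda(\nabla v,v')$.
\item Suppose that $V_\nu$ occurs exactly once in $V_\lambda\otimes V_\mu$, and let $\pi$ be the projection onto it. There is a constant $c\ne0$ such that
\[
\sum_ih_\lambda(v_i,v')\,h_\mu(w_i,w')=c\,h_\nu\Bigl(\pi\bigl(\textstyle\sum_i v_i\otimes w_i\bigr),\ \pi(v'\otimes w')\Bigr)
\]
whenever $\sum v_i\otimes w_i$ or $v'\otimes w'$ lies in $\cV_\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first formula is the definition of the action of $\kz$. For the second we must check that $S_\lambda(s_\lambda,s_\lambda)$ has no singular part on the boundary of the orbit.

The form $\omega_\lambda$ on the resolution gives a section of the degree zero direct image of the canonical right $\cD$-module. The direct image pairing of this section with itself is the current defining $H_\lambda$. By the decomposition theorem, this direct image is the sum of $\cI_\lambda$ and of modules $\cI_\mu$ with $\mu<\lambda$. The section is $G(O)$-invariant, and loop rotation acts on it with eigenvalue $-\scal\rho\lambda<-\scal\rho\mu$. By Theorem \ref{thm:BD}(3), it has no component in any $\cI_\mu$, and it is a multiple of $s_\lambda$. On the summand $\cI_\lambda$, the direct image pairing is a multiple of $S_\lambda$.

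(2) The pairing $S_\lambda$ exists on the total space of the family of Grassmannians, and is $\cD\otimes\bar\cD$-linear there. The horizontal lift of $\partial_x$ is a holomorphic vector field, so it acts on $S_\lambda(v,v')$ through the first argument only. It kills $q_1^*T$ and commutes with $q_{2*}$. Differentiation under the integral sign gives the formula.

(3) By Fubini's theorem, $h_\lambda(v,v')h_\mu(w,w')$ is the operator attached to the convolution of the two currents. This convolution is the direct image, under the convolution map, of the product current. So it is the value at $(v\otimes w,\,v'\otimes w')$ of the direct image pairing on $\cI_\lambda*\cI_\mu=\cI_{V_\lambda\otimes V_\mu}$. That pairing is nondegenerate by Theorem \ref{thm:kashiwara}. Its distinct isotypic components are orthogonal. Its restriction to $\cI_\nu$ is therefore $cS_\nu$ with $c\neq0$.
\end{proof}

Consider the ring of Pl\"ucker coordinates
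\[
\cR=\bigoplus_\lambda\cV_\lambda=\kz\otimes\bigoplus_\lambda V_\lambda ,
\]
with the Cartan product. It is a commutative domain, and $\nabla$ is a derivation of it.

\begin{prop}\label{prop:ring}
The map $\ell:\cR\to\mathrm{End}(\cD')$ given by $\ell(v)=h_\lambda(v,s_\lambda)$ for $v\in\cV_\lambda$ is a ring homomorphism. It extends the action of $\kz$, and
\[
\ell(\nabla^js_\lambda)=\partial_x^jH_\lambda(x).
\]
In particular, the Hecke operators commute with $A\otimes\bar A$ on $\cD'$.
\end{prop}

\begin{proof}
The vector $s_\lambda\otimes s_\mu$ lies in the Cartan component. So Lemma \ref{lem:matrix}(3) gives $\ell(v)\ell(w)=c\,\ell(vw)$, where $c$ depends only on $\lambda$ and $\mu$. Taking $v=s_\lambda$ and $w=s_\mu$ shows that $c=1$. The formula for derivatives follows from Lemma \ref{lem:matrix}(1) and (2). The Hecke operators commute with $A$ because $\cR$ is commutative. They commute with $\bar A$ because their kernels are real.
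\end{proof}

\subsection{Inversion and the Miura transform}\label{sec:inv}

\begin{lem}\label{lem:null}
Let $\lambda\ne0$. For $k$ large, $\cV_{k\lambda}$ is contained in the ideal of $\cR$ generated by the $\nabla^js_\lambda$, $j\ge0$.
\end{lem}

\begin{proof}
The ring $\bigoplus_kV_{k\lambda}$ is the homogeneous coordinate ring of the closed orbit $G^\vee/P\subset\mathbb P(V_\lambda^*)$. We claim that the linear forms $p_{-1}^jv_\lambda$ have no common zero on this orbit.

Their common zero set is closed and stable under the one-parameter group $\exp(\C p_{-1})$. If it is not empty, it contains a fixed point of this group, by Borel's theorem. A regular unipotent element has exactly one fixed point on $G^\vee/P$. Here this point is the lowest weight line of $V_\lambda^*$, on which $v_\lambda$ does not vanish. This proves the claim. By the Nullstellensatz,
\begin{equation}\label{eq:null}
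V_{k\lambda}=\sum_jV_{(k-1)\lambda}\cdot p_{-1}^jv_\lambda\qquad(k\gg0).
\end{equation}

Define the \textsl{depth} of a weight vector as the height of the difference between the highest weight and its weight. Depth is additive for the Cartan product, and \eqref{eq:null} is homogeneous for it. By Theorem \ref{thm:BD}(2), $\nabla^js_\lambda-p_{-1}^jv_\lambda$ is a $\kz$-linear combination of vectors of depth less than $j$. The lemma now follows from \eqref{eq:null} by induction on the depth.
\end{proof}

\begin{prop}\label{prop:kernel}
Let $\lambda\neq0$ and $T\in\cD'$. If $\partial_x^jH_\lambda(x)\,T=0$ at one point $x$ for all $j\ge0$, then $T=0$.
\end{prop}

\begin{proof}
Put $\mu=k\lambda$ with $k$ large. By Proposition \ref{prop:ring} and Lemma \ref{lem:null}, we have $h_\mu(w,s_\mu)T=0$ for every $w\in\cV_\mu$.

Let $(e_i)$ be a basis of $V_\mu$, and let $(e^i)$ be the dual basis of $V_{\mu^*}=V_\mu^*$. Choose $v'\in V_\mu^*$ with $v'(v_\mu)=1$. The trivial representation occurs once in $V_\mu^*\otimes V_\mu$. The element $\sum e^i\otimes e_i$ spans it, and $v'\otimes v_\mu$ has a nonzero projection to it. So Lemma \ref{lem:matrix}(3), with $\nu=0$, gives
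\[
\sum_ih_{\mu^*}(e^i,v')\,h_\mu(e_i,s_\mu)=c\cdot\mathrm{Id},\qquad c\ne0 .
\]
The left side kills $T$.
\end{proof}

Let $u$ take values in the Cartan subalgebra of $\kg^\vee$. Over any commutative differential $\C$-algebra, the connection $\partial+p_{-1}+u$ is equivalent, by a unique upper unipotent gauge transformation, to one of the form $\partial+p_{-1}+\sum M_i(u)p_i$. The $M_i$ are universal differential polynomials in $u$ \cite{DSo}. They define the \textsl{Miura transform}.

\begin{prop}\label{prop:miura}
Let $\psi\in\cH$ be a nonzero joint eigenvector of the Hecke operators, with eigenvalues $\beta_\lambda(x)$. There is a nonempty open subset of $X$ on which no $\beta_\lambda$ vanishes. Define $u$ there by $\scal\lambda u=\partial_x\log\beta_\lambda$. Then $\psi$ solves \eqref{eq:hitchin}, where $\chi$ is the Miura transform of $u$ and $\chi'=\chi^*$.
\end{prop}

\begin{proof}
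The $\beta_\lambda$ are smooth in $x$ and multiplicative in $\lambda$. Let $\mu$ be regular dominant. By Proposition \ref{prop:kernel}, $\beta_\mu$ is nonzero on a nonempty open set. Since $k\mu-\lambda$ is dominant for large $k$, no $\beta_\lambda$ vanishes there.

Let $\cR'$ be obtained from $\cR$ by inverting the $s_\lambda$. The inclusions $\cV_\lambda\to\cR'$ are horizontal linear forms which satisfy the Pl\"ucker relations. They define a horizontal Borel reduction of the universal oper over $\cR'$. This reduction is opposite to the oper reduction, because the $s_\lambda$ are invertible.

An upper unipotent gauge transformation therefore brings $\nabla$ to the form $\partial+p_{-1}+\mathbf u$, with $\mathbf u$ in the Cartan subalgebra over $\cR'$. In this gauge the linear form on $\cV_\lambda$ is $s_\lambda$ times the coefficient of $v_\lambda$. Horizontality, applied to $v_\lambda$, gives $\scal\lambda{\mathbf u}=\nabla s_\lambda/s_\lambda$. So $t_i=M_i(\mathbf u)$ in $\cR'$.

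Clearing denominators gives identities $s_\nu t_i=P_i$ in $\cR$, where $P_i$ is a polynomial in the $\nabla^js_\lambda$. Apply $\ell$, let the result act on $\psi$, and divide by $\beta_\nu$. We obtain
\[
t_i(x)\,\psi=M_i(u)(x)\,\psi
\]
on our open set. These operators $t_i(x)$ generate $A$, by Theorem \ref{thm:BD}(1). So $\psi$ is an eigenvector of $A$ with the stated character $\chi$.

The Hecke operators are real and normal, with $H_\lambda^*=H_{\lambda^*}$. Hence $\bar\psi$ is a joint eigenvector with eigenvalues $\bar\beta_\lambda=\beta_{\lambda^*}$. Its oper is the Miura transform of $-w_0u$, which is $\chi^*$. This is the second half of \eqref{eq:hitchin}.
\end{proof}

\subsection{Solutions of the Hitchin system}

Let $\Delta_\chi=\cD_{K^{1/2}}\otimes_A\C_\chi$. We use the following facts.
\begin{itemize}
\item The module $K^{-1/2}\otimes\Delta_\chi$ is a holonomic Hecke eigensheaf whose eigenvalue is the local system $\sigma_\chi$ of $\chi$. It is a nonzero flat bundle on each component of $\Bun^{vs}$. The local system $\sigma_\chi$ is irreducible \cite{BD}.
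\item This module has regular singularities \cite{AGKRRV} and is irreducible on each component \cite{FR}; see \cite[Theorem 1.12]{EFK2}.
\item For an irreducible local system $\sigma$, the category of Hecke eigensheaves with eigenvalue $\sigma$ is equivalent to the category of complexes of vector spaces. This is a consequence of the geometric Langlands theorem \cite{GR}.
\end{itemize}

\begin{lem}\label{lem:sol}
On each component of $\Bun$, the solutions of \eqref{eq:hitchin} in $\cD'$ form a space of dimension at most one. Restriction identifies it with the space of smooth solutions on $\Bun^{vs}$. Its dimension is one if $\chi$ is real and $\chi'=\chi^*$.
\end{lem}

\begin{proof}
Let $\cF_\chi$ be the perverse sheaf attached to $K^{-1/2}\otimes\Delta_\chi$. A solution is the same thing as a pairing between $\Delta_\chi$ and $\Delta_{\chi'}$. Theorem \ref{thm:kashiwara}, applied on charts, identifies it with a morphism
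\[
\cF_\chi\longrightarrow\DD\,\overline{\cF_{\chi'}} .
\]
On each component, both sheaves are simple and have full support. So these morphisms form a space of dimension at most one, which is unchanged by restriction to $\Bun^{vs}$. On that open set, all solutions are smooth.

Verdier duality changes the eigenvalue of a Hecke eigensheaf by the Chevalley involution, which takes $\sigma_{\chi^*}$ to $\sigma_\chi$. Complex conjugation conjugates the eigenvalue. So $\DD\,\overline{\cF_{\chi^*}}$ is an eigensheaf with eigenvalue $\overline{\sigma_\chi}$. If $\chi$ is real, it has the same eigenvalue as $\cF_\chi$. Both are perverse and simple on each component, so by the third fact above they are isomorphic.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
By Proposition \ref{prop:bounded}, the Hecke operators are bounded. They commute, and $H_\lambda(x)^*=H_{\lambda^*}(x)$, so they are normal. We have $H_\lambda(x)^*H_\lambda(x)=H_{\lambda+\lambda^*}(x)$. The coweight $\lambda+\lambda^*$ is self-dual and lies in the coroot lattice. By Proposition \ref{prop:riesz} this product is compact, hence so is $H_\lambda(x)$. Part (2) follows from Proposition \ref{prop:kernel}.
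\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Let $F$ be an ideal of finite codimension, and let $\cE_F\subset\cD'$ be the space it annihilates. Lemma \ref{lem:sol}, applied to a composition series of $(A\otimes\bar A)/F$, shows that $\cE_F$ has finite dimension. By Proposition \ref{prop:ring}, it is stable under the Hecke operators.

Take $\mu$ as in Proposition \ref{prop:riesz}, and decompose $\cE_F$ into joint generalized eigenspaces of the $H_\mu(x)$, $x\in X$. Each of them contains a joint eigenvector. By Theorem \ref{thm:hecke}(2), its eigenvalue is nonzero for some $x$. Proposition \ref{prop:riesz} now shows that $\cE_F$ lies in $\cH$ and consists of orbital integrals. Elements of $\cH$ are locally integrable on charts, by Proposition \ref{prop:bounded}.

The Hecke operators are commuting and normal, so $\cE_F$ is spanned by their joint eigenvectors. These solve systems \eqref{eq:hitchin}, by Proposition \ref{prop:miura}. The last assertion of the theorem follows from Lemma \ref{lem:sol}.
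\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alc}]
By Theorem \ref{thm:hecke}, $\cH$ is the Hilbert sum of the joint eigenspaces of the Hecke operators. By Proposition \ref{prop:miura}, each of them consists of solutions of \eqref{eq:hitchin} for a single pair $(\chi,\chi^*)$.

Let $\psi$ be a joint eigenvector. The operator $H_\lambda(x)$ shifts the components of $\Bun$ by the class of $\lambda$ in $\pi_1(G)$, and every class contains a dominant coweight. At a suitable $x$ all the $\beta_\lambda(x)$ are nonzero. So if $\psi$ vanished on one component, it would vanish on all of them. By Lemma \ref{lem:sol}, the joint eigenspace is therefore a line.

We have now proved Conjectures 1.2 and 1.7 of \cite{EFK2}. Under these two hypotheses, \cite[Theorem 1.10]{EFK2} states that each $\chi$ in the spectrum is real. In our notation, $\psi$ gives an isomorphism $\cF_\chi\simeq\DD\,\overline{\cF_{\chi^*}}$, and the Hecke eigenvalues $\sigma_\chi$ and $\overline{\sigma_\chi}$ of the two sides must agree.

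Conversely, for any pair $(\chi,\chi')$, the solutions of \eqref{eq:hitchin} form a finite dimensional subspace of $\cH$, by Theorem \ref{thm:reg}. It is stable under the Hecke operators, hence a sum of joint eigenlines. If it is nonzero, then $\chi$ is real and $\chi'=\chi^*$. For real $\chi$, Lemma \ref{lem:sol} gives exactly one line of solutions on each component. This proves (1), (3) and the orthogonal decomposition.

Since $\cH$ is separable, the set of real opers is countable. Opers are irreducible, so reality means that the monodromy and its conjugate define the same point of the character variety. The real opers thus form a real analytic subset of $\Op$. A countable real analytic set is discrete.
\end{proof}

\end{document}
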